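\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Ad}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Avg}{Avg}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dv}{div}

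\title{Average Ranks of Superelliptic Jacobians of 2-Power Exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11G10; Secondary 11G30, 11N45, 14H40}

\begin{document}

\begin{abstract}
Let $K$ be a number field, $m$ a power of $2$, and $n\geq 3$. We prove that the Jacobians of the curves $y^m=f(x)$, with $f$ monic of degree $n$ and ordered by height, have bounded average rank over $K$. If $n$ is odd and $K$ contains $\cos(2\pi/m)$, the average is at most $\frac32(m-1)$, independently of $n$. This extends a theorem of Bhargava and Gross from hyperelliptic curves to curves of arbitrarily large gonality. The explicit bound comes from an isogeny of Prym varieties whose kernel consists of ambiguous divisor classes, and whose Selmer group we show to have average size at most $3$.
\end{abstract}
\maketitle

\section{Introduction}

This article concerns Mordell--Weil ranks in families of cyclic covers of the projective line. Fix a number field $K$ and integers $m\geq2$ and $n\geq 3$. For a separable polynomial $f$, let $J_{m,f}$ be the Jacobian of the superelliptic curve $y^m=f(x)$. Put
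\[\cR_{m,n}(K):=\limsup_{X\to\infty}\frac{\sum_{f\in\cF(X)}\rk J_{m,f}(K)}{\#\cF(X)},\]
where $\cF(X)$ is the set of monic separable $f\in\cO_K[x]$ of degree $n$ and height at most $X$ (see \S\ref{ss:notation}). One expects $\cR_{m,n}(K)$ always to be finite.

For $m=2$ this is known. With slightly different normalisations of the height, Bhargava--Shankar \cite{BS} proved the bound $3/2$ for elliptic curves over $\QQ$, Bhargava--Gross \cite{BG} obtained the same bound for all odd $n$, and Shankar--Wang \cite{ShW} obtained $5/2$ for even $n\geq 6$. Bhargava--Shankar--Wang \cite{BSW} have recently extended these results to all number fields. Beyond hyperelliptic curves, Laga bounded the average rank in three families of trigonal curves of genus $3$ and $4$ \cite{LagaADE}, and in a family of bielliptic curves of genus $3$ \cite{LagaPrym}. Superelliptic curves have density zero in those families, so no bound for them follows. For $m>2$ there are results on individual Jacobians \cite{PS,Sch,Wang} and on the twists of a fixed one \cite{Chang,SW,Smith}. As far as we know, the finiteness of $\cR_{m,n}(K)$ has been open whenever the curves are non-hyperelliptic of genus at least $3$.

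We prove finiteness for every $K$ and $n$ when $m$ is a power of $2$.

\subsection{Main Results}

\begin{theorem}\label{thm:bounded}
For every number field $K$ and every $n\geq 3$ there is a constant $c(K,n)$ such that
\[\cR_{m,n}(K)\leq c(K,n)\,(m-1)\]
whenever $m$ is a power of $2$.
\end{theorem}

Under a condition on the base field, the bound does not grow with the degree.

\begin{theorem}\label{thm:sharp}
Let $m$ be a power of $2$, let $n\geq 3$ be odd, and suppose that $\zeta_m+\zeta_m^{-1}\in K$. Then
\[\cR_{m,n}(K)\leq \tfrac32(m-1).\]
Moreover, the upper average of $2^{\rk J_{m,f}(K)/(m-1)}$ is at most $3$.
\end{theorem}

\begin{remark}
The condition on $K$ is empty for $m=4$. So the Jacobians of the curves $y^4=f(x)$ over $\QQ$ have average rank at most $9/2$ in every odd degree. In general the curves in Theorem \ref{thm:sharp} have genus $(m-1)(n-1)/2$, and the rank is less than the genus outside a set of upper density at most $3\cdot2^{-(n-1)/2}$. For $n>2m$ they have gonality $m$, by the Castelnuovo--Severi inequality. We prove nothing about exponents $m$ with an odd prime factor.
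\end{remark}

\subsection{The Prym Selmer Group}
From now on $m\geq2$ is a power of $2$. We study $y^m=f(x)$ one double cover at a time.

\begin{definition}\label{def:prym}
Let $k$ be a field of characteristic $0$, let $d\in k^\times$, and let $f\in k[x]$ be monic and separable of degree $n$. Let $C$ and $C'$ be the smooth projective curves $dy^m=f(x)$ and $dy^{m/2}=f(x)$, with Jacobians $J$ and $J'$. Let $\rho:C\to C'$ be the double cover $(x,y)\mapsto(x,y^2)$, and let $\iota$ be its involution. Put
\[Q=Q^d_{m,f}:=J/\rho^*J',\qquad P:=(1-\iota)J,\]
and let $\phi:Q\to P$ be the isogeny induced by $1-\iota$. Write $\kappa:P(k)\to H^1(k,\ker\phi)$ for the connecting map. When $k=K$, the \emph{Prym Selmer group} $\Sel_\phi(Q)$ consists of the classes in $H^1(K,\ker\phi)$ which lie in $\kappa(P(K_v))$ at every place $v$.
\end{definition}

For $m=2$ this is the $2$-Selmer group of a hyperelliptic Jacobian. Our central result is that its average obeys the same bound for every $m$.

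\begin{theorem}\label{thm:selmer}
Let $K$ be a number field, let $n\geq3$ be odd, and fix $d\in K^\times$. Then
\[\limsup_{X\to\infty}\frac{\sum_{f\in\cF(X)}\#\Sel_\phi(Q^d_{m,f})}{\#\cF(X)}\leq 3.\]
\end{theorem}

The closest earlier result is due to Laga \cite{LagaPrym}. Using binary quartic forms, he showed that the corresponding Selmer group has average size exactly $3$ for the Prym surfaces of the curves $y^4+p_2xy^2+p_6y^2=x^3+p_8x+p_{12}$ over $\QQ$.

\subsection{Selmer Sets and Self-Adjoint Operators}
For odd $n$, the kernel of $\phi$ is the Galois module
\[M_f:=(\Res_{L/k}\mu_2)/\mu_2,\qquad L:=k[x]/(f),\]
which does not depend on $m$ or $d$. It is also the stabiliser in the representation of $\mathrm{SO}_n$ on self-adjoint operators used in \cite{BG}. Only the local conditions change with $m$.

In Definition \ref{def:admissible} we list the properties that local conditions on $M_f$ need for orbit counting. Theorem \ref{thm:count} shows that any conditions with these properties cut out Selmer sets of average size at most $3$. The main new step is to show that points of $P$ give rise to self-adjoint operators, and to integral ones at almost all places.

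\subsection{Outline}
Section \ref{sec:reduction} deduces Theorems \ref{thm:bounded} and \ref{thm:sharp} from Theorem \ref{thm:selmer} and, for even $n$, from a result of \cite{BSW}. Section \ref{sec:count} proves the general counting theorem. Section \ref{sec:descent} constructs operators from points of $P$, and Section \ref{sec:average} combines the two to prove Theorem \ref{thm:selmer}. The appendix contains a cohomological lemma.

\subsection{Notation and Conventions}\label{ss:notation}
We write $D=[K:\QQ]$, and $\Ad$ for the adeles of $K$. The absolute values $\|\cdot\|_v$ are normalised so that the product formula holds. For finite $v$, we write $\cO_v$ for the valuation ring and $I_v$ for the inertia group. Dimensions of finite groups are taken over $\FF_2$.

Let $B$ be the affine space of polynomials $f=x^n+c_1x^{n-1}+\dots+c_n$, and let $B^\circ$ be the locus where the discriminant $\Delta$ is nonzero. The height of $f\in B(\cO_K)$ is the maximum of $|\sigma c_i|^{1/i}$ over all $i$ and all embeddings $\sigma:K\to\CC$. Thus
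\[\#\cF(X)\asymp X^N,\qquad N:=Dn(n+1)/2.\]
We write $\Avg$ for the limit superior of the mean over $\cF(X)$ as $X\to\infty$.

\section{Reduction to the Prym Selmer Group}\label{sec:reduction}

We first describe the $2$-torsion of $Q$. We then bound the rank in two ways and deduce the main theorems. Throughout we use the isogeny
\begin{equation}\label{eq:decomp}
J_{m,f}\sim Q^1_{2,f}\times Q^1_{4,f}\times\dots\times Q^1_{m,f},
\end{equation}
which follows from Definition \ref{def:prym} by induction.

\subsection{Ambiguous Classes}
Keep the notation of Definition \ref{def:prym}. Let $\zeta=\zeta_m$ be a primitive $m$th root of unity, and let $\gamma(x,y)=(x,\zeta y)$ act on $J_{\bar k}$ by pushforward. Since $1+\iota=\rho^*\rho_*$, we have $\gamma^{m/2}=\iota=-1$ on $Q$. So $\ZZ[\zeta]$ acts on $Q_{\bar k}$ through $\gamma$. Put $\pi=1-\gamma$, so that $\pi^{m/2}$ is $2$ times a unit.

Let $Z$ be the set of roots of $f$, and put $p_\theta=(\theta,0)\in C(\bar k)$ for $\theta\in Z$. Let $E\subset\FF_2^Z$ be the group of subsets of even size. Put $E_m=E/\langle Z\rangle$ if $m\mid n$, and $E_m=E$ otherwise. For odd $n$ we have $E\cong\FF_2^Z/\langle Z\rangle=M_f$. The following is genus theory for the cover $\rho$; compare the description of $J[1-\zeta]$ in \cite{PS,Sch}.

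\begin{lemma}\label{lem:ambiguous}
\begin{enumerate}
\item The groups $Q[\pi^i]$, for $0\leq i\leq m/2$, form a Galois-stable filtration of $Q[2]$ whose graded pieces are all isomorphic to $E_m$.
\item If $n$ is odd then $\ker\phi=Q[\pi]\cong M_f$. The class of an $\iota$-invariant divisor of degree $0$ corresponds to the set of $\theta$ for which its multiplicity at $p_\theta$ is odd.
\item The isogeny $\phi$ is isomorphic over $k$ to its dual.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The Galois conjugates of $\pi$ are of the form $1-\gamma^a$ with $a$ odd. Each is $\pi$ times a unit congruent to $1$ modulo $\pi$. So the filtration is stable, and $\pi^{i-1}$ identifies the $i$th graded piece with $Q[\pi]$ equivariantly.

The curve $C$ has $e=\gcd(m,n)$ points at infinity, and $y$ has a pole of order $n/e$ at each. By Riemann--Hurwitz, $2\dim J=(m-1)(n-1)+1-e$. Hence $2\dim Q=\frac m2\dim E_m$, so $\#Q[\pi]=\#E_m$.

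Given an even subset of $Z$, take a divisor $\fd=\sum a_\theta p_\theta$ of degree $0$ with $a_\theta$ odd exactly on that subset. Each $2p_\theta$ is a pullback and each $p_\theta$ is fixed by $\gamma$, so this defines an equivariant homomorphism $E\to Q[\pi]$. Suppose that $\fd=\rho^*\fd'+\dv(u)$. Then $u^\iota=\pm u$, so $u$ lies in $\bar k(C')$ or in $y\bar k(C')$. In the first case the subset is empty, and in the second it is $Z$. If $m\nmid n$, then $\rho$ ramifies at infinity and $y$ has odd order there, which excludes the second case. If $m\mid n$, then the polar divisor of $y$ is a pullback, so $Z$ does lie in the kernel. Thus $E_m$ embeds in $Q[\pi]$, and the orders agree.

(2) Suppose that $\iota\fd-\fd=\dv(u)$. After scaling, $uu^\iota=1$, so $u=w/w^\iota$ by Hilbert's Theorem 90, and $\fd+\dv(w)$ is invariant. For odd $n$ the ramification points of $\rho$ are the $p_\theta$ and the unique point $\infty$ at infinity. So $\ker\phi$ is generated by the classes of $p_\theta-\infty$, whose sum is $\dv(y)$. These classes lie in $Q[\pi]$, and they generate it by the proof of (1).

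(3) The endomorphism $1-\iota$ is self-dual for the canonical polarisation of $J$. It factors as $J\to Q\xrightarrow{\phi}P\to J$: a quotient by an abelian subvariety, an isogeny, and a closed immersion. Such a factorisation is unique up to isomorphism, and its dual is another one.
\end{proof}

\subsection{Fields Containing $\zeta_m+\zeta_m^{-1}$}
The endomorphism $\pi$ need not be defined over $K$. As in \cite{SW}, we descend it to an isogeny between twists.

\begin{proposition}\label{prop:rank}
Suppose that $n$ is odd, $m\geq4$ and $\zeta+\zeta^{-1}\in K$. Put
\[d_0=(1-\zeta)^m=-(2-\zeta-\zeta^{-1})^{m/2}\in K^\times.\]
For $f\in B^\circ(K)$, write $Q=Q^1_{m,f}$ and $\tilde Q=Q^{d_0}_{m,f}$. Then
\[\rk Q(K)\leq\frac m4\left(\dim\Sel_\phi(Q)+\dim\Sel_\phi(\tilde Q)\right).\]
\end{proposition}

\begin{proof}
The map $(x,y)\mapsto(x,(1-\zeta)y)$ induces an isomorphism $\beta:\tilde Q\to Q$ over $K(\zeta)$ which commutes with $\gamma$. Put $\bar\pi=1-\gamma^{-1}=-\gamma^{-1}\pi$, and consider
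\[\psi=\beta^{-1}\pi:Q\to\tilde Q,\qquad\tilde\psi=\bar\pi\beta:\tilde Q\to Q.\]
A nontrivial automorphism of $K(\zeta)/K$ inverts $\zeta$. It therefore exchanges $\pi$ and $\bar\pi$, and sends $\beta$ to $-\gamma^{-1}\beta$. Hence $\psi$ and $\tilde\psi$ are defined over $K$.

By Lemma \ref{lem:ambiguous}(2), these maps have the same kernels as the isogenies $\phi$ of $Q$ and $\tilde Q$. So their cokernels on $K$-points embed in the two Selmer groups. Finally, $(\tilde\psi\psi)^{m/4}=(\pi\bar\pi)^{m/4}$ is $2$ times a $K$-automorphism of $Q$. It follows that
\[2^{\rk Q(K)}\leq[Q(K):2Q(K)]\leq\left(\#\Sel_\phi(Q)\cdot\#\Sel_\phi(\tilde Q)\right)^{m/4}.\qedhere\]
\end{proof}

\subsection{Arbitrary Number Fields}
Now let $K$ and $n\geq3$ be arbitrary. We bound the rank by one auxiliary Selmer group plus local terms, which outside a fixed set of places are supported where a square divides the discriminant. Paterson \cite{Pat} uses this technique, with a sieve for the local terms, for elliptic curves over multiquadratic fields.

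For separable $f\in B(\cO_K)$, put
\[\Sigma(f):=\{v:\ v\mid2\infty\ \text{ or }\ v(\Delta(f))\geq2\}.\]
We write $V_2A$ for the rational $2$-adic Tate module of an abelian variety $A$.

\begin{lemma}\label{lem:conductor}
Let $v\notin\Sigma(f)$. The $I_v$-invariants have codimension $v(\Delta(f))$ in $J_{2,f}[2]$, and codimension $(m-1)\,v(\Delta(f))$ in $V_2J_{m,f}$.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the normalisation of $\mathbb P^1_{\cO_v}$ in the function field of $y^m=f(x)$. It is smooth along $x=\infty$, since there the equation is \'etale locally $y^m=x^n$ and $v\nmid m$. If $v(\Delta(f))=0$, then $\mathcal C$ is smooth for every $m$ and both claims follow.

Suppose that $v(\Delta(f))=1$. The reduction $\bar f$ has one double root $a$, and its other roots are simple. By Hensel's lemma, $f$ has a quadratic factor whose discriminant has valuation $1$. So $\cO_v[x]/(f)$ is regular, and $I_v$ acts on $Z$ through a transposition. A transposition acts on $J_{2,f}[2]\cong E_2$ as a nontrivial transvection, which proves the first claim.

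The model $\mathcal C$ is smooth away from the point $(a,0)$ of its special fibre. It is regular at that point, because the quotient by $y$ is regular. The special fibre is geometrically integral, as $\bar f$ has a simple root. Hence $\mathrm{Pic}^0_{\mathcal C/\cO_v}$ is the N\'eron model of $J_{m,f}$ \cite[\S9.5, Theorem 1]{BLR}.

The normalisation of the special fibre has two points above $(a,0)$. By Riemann--Hurwitz it has genus $\dim J_{m,f}-m/2$. So the special fibre of the N\'eron model has abelian rank $\dim J_{m,f}-m/2$ and toric rank $1$. Its rational $2$-adic Tate module is $(V_2J_{m,f})^{I_v}$, which therefore has dimension $2\dim J_{m,f}-m+1$.
\end{proof}

\begin{proposition}\label{prop:transfer}
There is a constant $c_0=c_0(K,n)$ such that, for all separable $f\in B(\cO_K)$ and all $m$,
\[\rk J_{m,f}(K)\leq(m-1)\left(\dim\Sel_2(J_{2,f}/K)+c_0\,\#\Sigma(f)\right).\]
\end{proposition}

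\begin{proof}
Write $\Sigma=\Sigma(f)$, and write $H^1_\Sigma$ for the classes in $H^1(K,-)$ which vanish on $I_v$ for all $v\notin\Sigma$. Let $A$ be the product in \eqref{eq:decomp}. By Lemma \ref{lem:ambiguous}(1), $A[2]$ has a filtration whose graded pieces are $m-1$ copies of $J_{2,f}[2]$ and at most $m-1$ copies of $\FF_2$. Lemma \ref{lem:conductor} verifies the hypothesis of Lemma \ref{lem:devissage}, so
\[\rk A(K)\leq(m-1)\left(\dim H^1_\Sigma(J_{2,f}[2])+\dim H^1_\Sigma(\FF_2)\right).\]

The groups $H^1(K_v,J_{2,f}[2])$ and $H^1(K_v,\FF_2)$ have dimension $O_{K,n}(1)$. At a cost of $O_{K,n}(\#\Sigma)$ we may thus pass to the classes which are locally trivial at all $v\in\Sigma$. For $\FF_2$ these are characters of the class group of $K$. For $J_{2,f}[2]$ they lie in $\Sel_2(J_{2,f}/K)$. Indeed, at $v\notin\Sigma$ the local Kummer image is unramified, by Lemma \ref{lem:devissage} applied to $J_{2,f}$. It is then the whole unramified subgroup, since both have order $\#J_{2,f}(K_v)[2]$.
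\end{proof}

\begin{lemma}\label{lem:localsum}
We have $\Avg\#\Sigma(f)<\infty$.
\end{lemma}

\begin{proof}
For $f\in\cF(X)$, the norm of $\Delta(f)$ is nonzero and $O(X^{Dn(n-1)})$. So only $O(1)$ primes of norm greater than $X^{1/2}$ divide $\Delta(f)$.

Let $\fp$ have norm $q\leq X^{1/2}$. Each class in $B(\cO_K/\fp^2)$ contains $O(X^Nq^{-2n})$ elements of $\cF(X)$. As $\Delta$ is irreducible, the hypersurface $\Delta=0$ has $O(q^{n-2})$ singular points and $O(q^{n-1})$ smooth points modulo $\fp$. Hence $\Delta$ vanishes on $O(q^{2n-2})$ classes modulo $\fp^2$. These primes therefore contribute $O(\sum_\fp q^{-2})=O(1)$ to the average.
\end{proof}

\begin{lemma}\label{lem:hyperelliptic}
We have $\Avg\#\Sel_2(J_{2,f}/K)<\infty$.
\end{lemma}

\begin{proof}
For odd $n$ this is Theorem \ref{thm:selmer} with $m=2$. For even $n$ we convert a result of \cite{BSW} to our ordering. Let $\lambda\in K^\times$ act on $B^\circ(K)$ by $c_i\mapsto\lambda^{2i}c_i$. Order the orbits by
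\[\mathrm{ht}(f)=\mathrm N(\fa_f)\prod_{v\mid\infty}\max_i\|c_i\|_v^{1/2i},\qquad\fa_f=\{\lambda\in K:\lambda^{2i}c_i\in\cO_K\text{ for all }i\}.\]
By \cite[Theorem 5]{BSW}, the upper average of $\#\Sel_2(J_{2,f}/K)$ in this ordering is at most $6$. There are $O(Y^{n(n+1)})$ orbits with $\mathrm{ht}\leq Y$ \cite{Deng}, so the sum of $\#\Sel_2$ over them is $O(Y^{n(n+1)})$.

Take $Y=X^{D/2}$. Every $f\in\cF(X)$ has $1\leq\mathrm{ht}(f)\leq Y$. The members of its orbit in $\cF(X)$ come from those $\lambda\in\fa_f$ with $|\sigma\lambda|\leq X^{1/2}/\max_i|\sigma c_i|^{1/2i}$ for all $\sigma$. The standard bound for the points of an ideal in a parallelotope shows that there are $O_K(Y/\mathrm{ht}(f))$ of them. Summing over dyadic ranges of $\mathrm{ht}$ gives $\sum_{f\in\cF(X)}\#\Sel_2(J_{2,f}/K)\ll Y^{n(n+1)}=X^N$.
\end{proof}

\subsection{Proof of the Main Results (Assuming Theorem \ref{thm:selmer})}

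\begin{proof}[Proof of Theorem \ref{thm:bounded}]
Average Proposition \ref{prop:transfer} over $\cF(X)$, and apply Lemmas \ref{lem:localsum} and \ref{lem:hyperelliptic}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
The hypothesis on $K$ also holds for every divisor $m'$ of $m$. By \eqref{eq:decomp} and Proposition \ref{prop:rank},
\[\rk J_{m,f}(K)\leq\sum_jw_js_j(f),\]
where each $s_j(f)$ is the dimension of a Prym Selmer group covered by Theorem \ref{thm:selmer}. There is one term of weight $1$ for $m'=2$, and two terms of weight $m'/4$ for each $m'=4,8,\dots,m$. So $\sum_jw_j=m-1$. Since $2s\leq2^s$ for integers $s\geq0$, we have $\Avg s_j\leq3/2$, which gives the first claim. The second follows from $\Avg2^{s_j}\leq3$ and the convexity of $s\mapsto2^s$.
\end{proof}

\section{Averages of Selmer Sets}\label{sec:count}

For the rest of the article $n=2g+1$ is odd. This section makes no reference to curves. The method is that of \cite{BG,BSW}, with the volume computation done adelically as in \cite{Poonen}. We give a full proof because our local conditions and ordering differ from those in the theorems stated there.

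\subsection{Orbits}
Let $W=\ZZ^n$, with $\langle e_i,e_j\rangle=1$ if $i+j=n+1$ and $0$ otherwise. Let $G=\mathrm{SO}(W)$ act by conjugation on the space $V$ of self-adjoint operators. The entries $b_{ij}=\langle Te_i,e_j\rangle$ with $i\leq j$ are coordinates on $V$. Write $f_T\in B$ for the characteristic polynomial of $T$, and $V^\circ$ for the preimage of $B^\circ$.

Let $k$ have characteristic $0$, let $f\in B^\circ(k)$, and put $L=k[x]/(f)$. As $n$ is odd,
\[H^1(k,M_f)=L^\times/k^\times L^{\times2}.\]
Let $\tau:L\to k$ be the coefficient of $x^{n-1}$ in the basis $1,x,\dots,x^{n-1}$. For $\alpha\in L^\times$, let $L_\alpha$ be $L$ with the nondegenerate form $(a,b)\mapsto\tau(\alpha ab)$. We call the class of $\alpha$ \emph{split} if $L_\alpha$ has a totally isotropic subspace of dimension $g$.

If $T\in V(k)$ has $f_T=f$, then $W_k$ is a free $L$-module of rank one. So it is $L$-linearly isometric to some $L_\alpha$. We write $\alpha(T)\in H^1(k,M_f)$ for the class of $\alpha$.

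\begin{lemma}[\cite{BG}]\label{lem:orbits}
The map $T\mapsto\alpha(T)$ is a bijection from the $G(k)$-orbits with characteristic polynomial $f$ to the split classes. The stabiliser of $T$ is isomorphic to $M_f$.
\end{lemma}

\begin{proof}
As $n$ is odd, a split space of dimension $n$ becomes isometric to $W_k$ after scaling by an element of $k^\times$, which is unique up to squares. This gives the bijection for $\mathrm O(W)(k)$-orbits. The stabiliser in $\mathrm O(W)$ is $\Res_{L/k}\mu_2$. Finally $\mathrm O(W)=G\times\{\pm1\}$, and $-1$ acts trivially on $V$.
\end{proof}

\begin{definition}\label{def:admissible}
Let $\cL$ be a collection of subsets $\cL_v(f)\subseteq H^1(K_v,M_f)$, one for each place $v$ and each $f\in B^\circ(K_v)$. We call $\cL$ \emph{admissible} if the following hold.
\begin{enumerate}
\item Every element of $\cL_v(f)$ is split.
\item For almost all finite $v$, and all separable $f\in B(\cO_v)$, every element of $\cL_v(f)$ is $\alpha(T)$ for some $T\in V(\cO_v)$ with $f_T=f$.
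\item We have $\#\cL_v(f)=\|2\|_v^{-g}\,\#M_f(K_v)$.
\item The set $Y_v=\{T\in V^\circ(K_v):\alpha(T)\in\cL_v(f_T)\}$ is open and closed in $V^\circ(K_v)$. For $v\mid\infty$ it is stable under scaling by $\RR_{>0}$.
\end{enumerate}
For $f\in B^\circ(K)$, let $\Sel_\cL(f)$ be the set of classes in $H^1(K,M_f)$ which lie in $\cL_v(f)$ for all $v$.
\end{definition}

\begin{theorem}\label{thm:count}
If $\cL$ is admissible, then $\Avg\#\Sel_\cL(f)\leq3$.
\end{theorem}

\subsection{Local Preliminaries}
Choose Haar measures on the $K_v$ with $\vol(\cO_v)=1$ for finite $v$ and $\vol(\Ad/K)=1$. Let $dT$ and $df$ be the coordinate volume forms on $V$ and $B$, and let $d\xi$ be an invariant volume form on $G$ over $\QQ$. These give the Tamagawa measures on adelic points, and $\vol(G(K)\backslash G(\Ad))=2$ \cite{Weil}.

The map $V^\circ\to B^\circ$ is smooth, and its geometric fibres are single orbits. The pullback of $dT/df$ along the orbit map of $T$ is $j(T)\,d\xi$, where $j$ is an invariant unit on $V^\circ$. So $j$ is a constant times a power of $\Delta$. Since $\dim V=1+2+\dots+n$, it is homogeneous of degree $0$, hence constant. We scale $d\xi$ so that $j=1$. For measurable $\Phi\geq0$ on $V(K_v)$, we then have
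\begin{equation}\label{eq:jacobian}
\int_{V(K_v)}\Phi\,dT=\int_{B^\circ(K_v)}\frac{\sum_TO(\Phi,T)}{\#M_f(K_v)}\,df,\qquad O(\Phi,T):=\int_{G(K_v)}\Phi(\xi^{-1}\cdot T)\,d\xi,
\end{equation}
where $T$ runs over the $G(K_v)$-orbits with $f_T=f$.

Put $U_v^0=B(\cO_v)$ for finite $v$, and $U_v^0=\{f\in B(K_v):|c_i|\leq1\text{ for all }i\}$ for $v\mid\infty$.

\begin{lemma}\label{lem:compact}
For each $v$, some compact subset of $V(K_v)$ meets every orbit in $V^\circ(K_v)$ whose characteristic polynomial lies in $U_v^0$.
\end{lemma}

\begin{proof}
Identify $W_{K_v}$ with $L_\alpha$, so that $T$ is multiplication by $x$. Let $v$ be finite, with uniformiser $\varpi$. The maximal order of $L$ contains $x$ and is a product of discrete valuation rings. The dual lattice of a fractional ideal $\Lambda$ is $\Lambda^\vee=\mathfrak c\Lambda^{-1}$, with $\mathfrak c$ independent of $\Lambda$. So we can choose $\Lambda$ with $\varpi\Lambda^\vee\subseteq\Lambda\subseteq\Lambda^\vee$.

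The Gram matrices of all lattices with this property form a compact set of invertible symmetric matrices, on which $\mathrm{GL}_n(\cO_v)$ has open orbits. So such lattices fall into finitely many $G(K_v)$-orbits. Hence a conjugate of $T$ preserves one of finitely many fixed lattices.

Now let $v\mid\infty$. Treating each factor of $L$ separately, we find an orthogonal basis of vectors of norm $\pm1$ in which the entries of $T$ are bounded by the roots of $f$. Any two such bases, suitably ordered, differ by an isometry.
\end{proof}

\subsection{The Cusp Estimate}
Let $V^*$ be the set of $T\in V^\circ(K)$ with $\alpha(T)\neq1$.

\begin{lemma}\label{lem:reducible}
Let $T\in V(K)$. Then $T\notin V^*$ in each of the following cases:
\begin{enumerate}
\item for some $1\leq l\leq g$, we have $b_{ij}=0$ whenever $i\leq l$ and $j\leq n-l$;
\item we have $b_{ij}=0$ whenever $i,j\leq g$.
\end{enumerate}
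\end{lemma}

\begin{proof}
Let $W_l$ be the $K$-span of $e_1,\dots,e_l$, so that $W_l^\perp=W_{n-l}$. In case (1), $T$ preserves the isotropic subspace $W_l$. Its characteristic polynomials on $W_l$ and $W_K/W_l^\perp$ agree, so $\Delta(f_T)=0$.

In case (2) we may assume $T\in V^\circ(K)$. We have $TW_g\subseteq W_g^\perp$, and $W_g$ has codimension $1$ in $W_g^\perp$. Imposing one linear condition at a time, we find $w\neq0$ with $w,Tw,\dots,T^{g-1}w\in W_g$. Then $\langle w,T^iw\rangle=0$ for $0\leq i\leq n-2$. In $L_\alpha$ this says that $\tau(\alpha w^2x^i)=0$ for those $i$, so $\alpha w^2\in K$. As $L$ is reduced, $\alpha w^2\neq0$, and so $\alpha(T)=1$.
\end{proof}

\begin{proposition}\label{prop:mean}
Let $\Phi=\prod_v\Phi_v$ on $V(\Ad)$. Assume that each $\Phi_v$ is nonnegative, bounded, compactly supported and continuous outside a closed null set. Assume also that $\Phi_v$ is the indicator function of $V(\cO_v)$ for almost all $v$. Put $\Phi_X(T)=\Phi(X^{-1}T)$, where $X\geq1$ acts at the archimedean places only. Then
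\[\limsup_{X\to\infty}X^{-N}\int_{G(K)\backslash G(\Ad)}\sum_{T\in V^*}\Phi_X(\xi^{-1}\cdot T)\,d\xi\leq2\int_{V(\Ad)}\Phi\,dT.\]
\end{proposition}

\begin{proof}
Put $F_X(\xi)=X^{-N}\sum_{T\in V^*}\Phi_X(\xi^{-1}\cdot T)$. For fixed $\xi$, the same expression summed over all of $V(K)$ is a Riemann sum, since $N=D\dim V$. So $\limsup_XF_X(\xi)\leq\int\Phi$. By the reverse Fatou lemma, it suffices to dominate the $F_X$ by an integrable function.

Consider $a=\mathrm{diag}(t_1,\dots,t_n)$ with $t_i>0$ and $t_it_{n+1-i}=1$, embedded diagonally at the archimedean places. Put $s_i=t_i/t_{i+1}$. Then $s_{n-i}=s_i$, $t_g=s_g$ and $t_1=s_1\cdots s_g$. The product of the positive roots is
\[\delta(a)=\prod_{i<j,\ i+j\leq n+1}t_it_j,\]
the factors with $i+j=n+1$ being $1$. A Siegel set covers $G(K)\backslash G(\Ad)$ \cite{Springer}. So there are $c>0$ and a compact $\Omega\subset G(\Ad)$ such that, for measurable $F\geq0$,
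\[\int_{G(K)\backslash G(\Ad)}F\,d\xi\ll\int_{s_1,\dots,s_g\geq c}\ \sup_{\omega\in\Omega}F(a\omega)\,\delta(a)^{-D}\prod_{i=1}^g\frac{ds_i}{s_i}.\]
It is therefore enough to prove that, uniformly in this region and in $X\geq1$,
\begin{equation}\label{eq:dominate}
F_X(a\omega)\ll\delta(a)^D\,t_1^{-D/2g}.
\end{equation}

If $T$ contributes to $F_X(a\omega)$, then its entries lie in a fixed fractional ideal and satisfy $|\sigma b_{ij}|\ll X/(t_it_j)$ for all $\sigma$. In particular $b_{ij}=0$ once $t_it_j/X$ is large enough. We have $t_i\gg t_j$ for $i\leq j$, and $t_lt_{n-l}=s_l$. So Lemma \ref{lem:reducible} shows that $F_X(a\omega)=0$ unless
\begin{equation}\label{eq:range}
s_l\ll X\ \text{ for all }l,\qquad s_g\ll X^{1/2}.
\end{equation}

Assume \eqref{eq:range}. There are $O(\max\{1,X/(t_it_j)\}^D)$ choices for $b_{ij}$, and $\prod_{i\leq j}t_it_j=1$. Hence
\[F_X(a\omega)\ll\prod_{i\leq j}\max\{1,t_it_j/X\}^D.\]
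The factors with $i+j>n$ are $O(1)$. If $i+j\leq n$, then $t_it_{j+1}\gg1$ and $t_it_j/X=t_it_{j+1}s_j/X\ll t_it_{j+1}$. So
\[\max\{1,t_it_j/X\}\ll t_it_{j+1},\]
and the product of these upper bounds is exactly $\delta(a)$.

For $(i,j)=(1,g)$ the bound just used is $t_1$, and we improve it. By \eqref{eq:range} we have $t_1\ll X^g$, so
\[t_1t_g/X\ll t_1X^{-1/2}\ll t_1^{1-1/2g}.\]
Since also $t_1^{1-1/2g}\gg1$, this proves \eqref{eq:dominate}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:count}}
Let $U=\prod_vU_v$, where $U_v=U_v^0$ except at finitely many finite places, at which $U_v$ is a compact open subset of $U^0_v$. Let $\cF_U(X)$ be the set of $f\in\cF(X)$ lying in $U_v$ for all finite $v$. We claim that
\begin{equation}\label{eq:weighted}
\limsup_{X\to\infty}X^{-N}\sum_{f\in\cF_U(X)}\frac{\#(\Sel_\cL(f)\setminus\{1\})}{\#M_f(K)}\leq2\vol(U).
\end{equation}

Let $S$ be a finite set of places containing those dividing $2\infty$, those with $U_v\neq U_v^0$, and the exceptions in Definition \ref{def:admissible}(2). Put $Y_v'=\{T\in Y_v:f_T\in U_v\}$. For $v\notin S$, let $\Phi_v$ be the indicator function of $V(\cO_v)$. Condition (2) gives $O(\Phi_v,T)\geq\vol G(\cO_v)$ for $T\in Y_v'$.

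For $v\in S$, Lemma \ref{lem:compact} provides a continuous, compactly supported $\Psi_v\geq0$ such that $O(\Psi_v,T)$ is bounded away from $0$ on $Y_v'$. This orbital integral is finite and continuous on $V^\circ(K_v)$, because $G$ acts properly on $V^\circ$. Put
\[\Phi_v(T)=\Psi_v(T)/O(\Psi_v,T)\quad\text{for }T\in Y_v',\]
and $\Phi_v=0$ elsewhere. By condition (4), $\Phi_v$ meets the requirements of Proposition \ref{prop:mean}. Its orbital integral is the indicator function of $Y_v'$. So \eqref{eq:jacobian}, Lemma \ref{lem:orbits} and conditions (1) and (3) give $\int\Phi_v=\|2\|_v^{-g}\vol(U_v)$. By the product formula, $\int\Phi=\vol(U)$.

Let $f\in\cF_U(X)$ and $1\neq\alpha\in\Sel_\cL(f)$. The class $\alpha$ is split everywhere locally, hence split by Hasse--Minkowski. So it corresponds to a $G(K)$-orbit in $V^*$, say that of $T$. By unfolding, this orbit contributes
\[\frac1{\#M_f(K)}\int_{G(\Ad)}\Phi_X(\xi^{-1}\cdot T)\,d\xi\geq\frac1{\#M_f(K)}\prod_{v\notin S}\vol G(\cO_v)\]
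to the integral in Proposition \ref{prop:mean}. Here we used that $X^{-1}T\in Y_v'$ for $v\mid\infty$. The last product tends to $1$ as $S$ grows, and \eqref{eq:weighted} follows.

It remains to remove the weights. If $M_f(K)\neq0$ then $f$ is reducible, and so it is reducible modulo every prime. At least a proportion $1/2n$ of the monic polynomials of degree $n$ over a finite field are irreducible. Hence all reducible $f\in\cF(X)$ lie in $\cF_U(X)$ for sets $U$ of arbitrarily small volume. As $\#M_f(K)\leq2^{2g}$, their nontrivial Selmer elements number $o(X^N)$ in total, by \eqref{eq:weighted}.

Finally take $U=\prod_vU_v^0$, for which $\#\cF(X)\sim\vol(U)X^N$. Then \eqref{eq:weighted} shows that the nontrivial Selmer elements have upper average at most $2$. The trivial class adds at most $1$. \qed

\section{Descent on the Prym Variety}\label{sec:descent}

We return to the notation of Definition \ref{def:prym}, with $n=2g+1$. Our aim is to show that the classes $\kappa(z)$ are split, and that at good places they come from integral operators.

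Let $R=k[x,y]/(dy^m-f(x))$ be the ring of functions on $C\setminus\{\infty\}$. Then $R/yR=L$. As $\infty$ is rational, $J(k)$ is the ideal class group of $R$, and likewise $J'(k)$ is that of the subring $k[x,y^2]$. Write $\deg$ for the order of the pole at $\infty$, so that $\deg x=m$ and $\deg y=n$. The monomials $x^iy^j$ with $0\leq i<n$ and $j\geq0$ form a basis of $R$. Their degrees are distinct, because $\gcd(m,n)=1$.

Fix $z\in P(k)$ and represent it by an ideal $I\subseteq R$ prime to $y$. Since $\rho_*z=0$, the norm of $I$ is principal. That is,
\[II^\iota=hR\qquad\text{for some }h=h^\iota.\]
The image of $h$ in $L$ is a unit, which we also denote by $h$.

\subsection{The Connecting Map}

\begin{lemma}\label{lem:kummer}
The class $\kappa(z)\in L^\times/k^\times L^{\times2}$ is that of $h$.
\end{lemma}

\begin{proof}
Over $\bar k$ we can write $I=u\,\fa/\fa^\iota$, where $\fa$ is an ideal prime to $y$ and $u\in\bar k(C)^\times$. Then $u$ is a unit at every $p_\theta$. The function $uu^\iota/h$ is a unit of $R\otimes\bar k$, hence constant, and we scale $u$ so that $uu^\iota=h$. The image of $u$ in $L\otimes\bar k$ is then a square root of $h$.

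For $\sigma\in\mathrm{Gal}(\bar k/k)$, the function $\sigma(u)/u$ has norm $1$, so it equals $w/w^\iota$ for some $w$. As $\sigma I=I$, the ideal $w\,\sigma(\fa)/\fa$ is $\iota$-invariant. Its class in $Q$ is the value at $\sigma$ of a cocycle representing $\kappa(z)$.

By Lemma \ref{lem:ambiguous}(2), this value is the set of $\theta$ such that $w$ has odd order at $p_\theta$. Since $y$ is a uniformiser at $p_\theta$ and $y^\iota=-y$, these are exactly the $\theta$ where $\sigma(u)/u$ takes the value $-1$. This is the Kummer cocycle of $h$.
\end{proof}

\subsection{Rational Orbits}
The isotropic subspace will consist of global sections of a line bundle, as in Mumford's treatment of theta characteristics \cite{Mum}.

\begin{proposition}\label{prop:split}
The class $\kappa(z)$ is split.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:kummer} it suffices to treat $L_{1/h}$. Put $\ell=\dim_kR/I$, so that $\deg h=2\ell$. The space
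\[I(j)=\{a\in I:\deg a\leq\ell+j\}\]
is $H^0(C,\mathcal N(j\infty))$ for a line bundle $\mathcal N$ of degree $0$ with $\mathcal N^{-1}\cong\iota^*\mathcal N$.

The curve $C$ has genus $(m-1)g$. The differential $dx/y^{m-1}$ has no zero or pole away from $\infty$, so $(2(m-1)g-2)\infty$ is a canonical divisor. The Serre dual of $\mathcal N((mg-1)\infty)$ is therefore $\iota^*\mathcal N((mg-n)\infty)$, and Riemann--Roch gives
\[\dim_kI(mg-1)-\dim_kI(mg-n)=g.\]
The kernel of the reduction map $I(mg-1)\to I/yI=L$ is $y\,I(mg-n-1)$. So the image has dimension at least $g$.

For $a,b\in I(mg-1)$, the function $ab^\iota/h$ lies in $R$ and has degree at most $2mg-2$. This is less than $\deg x^{n-1}=2mg$, so the monomial $x^{n-1}$ does not occur in it. As $\iota$ acts trivially on $L$, reduction modulo $y$ gives $\tau(ab/h)=0$. Hence the image is totally isotropic in $L_{1/h}$.
\end{proof}

\subsection{Integral Orbits}
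We extend a self-dual module across a codimension two subset of a regular surface. Laga \cite{LagaADE} uses the same principle to construct integral orbits in his families.

\begin{proposition}\label{prop:integral}
Let $k=K_v$ with $v$ finite and $v\nmid2$. Suppose that $d\in\cO_v^\times$ and $f\in\cO_v[x]$. Then $\kappa(z)=\alpha(T)$ for some $T\in V(\cO_v)$ with $f_T=f$.
\end{proposition}

\begin{proof}
Let $\tilde\tau:k(C)\to k(y)$ be the coefficient of $x^{n-1}$ in the basis $1,x,\dots,x^{n-1}$. Define
\[H(a,b)=\tilde\tau(ab^\iota/h).\]
This form is hermitian for the involution $y\mapsto-y$. For any ring $\Lambda$ with $\cO_v[y]\subseteq\Lambda\subseteq k(y)$, the pairing $\tilde\tau(ab)$ is perfect on $\Lambda[x]\subseteq k(C)$, because $f(x)-dy^m$ is monic in $x$. Take $\Lambda=k[y]$ and use $I^\iota/h=I^{-1}$. We see that $I$ is a self-dual $k[y]$-lattice for $H$. Modulo $y$ it gives the space $L_{1/h}$.

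Now let $\varpi$ be a uniformiser of $\cO_v$, and let $\Lambda$ be the localisation of $\cO_v[y]$ at the prime $(\varpi)$. The polynomial $f(x)-dy^m$ is irreducible over the residue field of $\Lambda$. Indeed, its Newton polygon at $y=\infty$ is a single segment whose slope has denominator $n$. So $\Lambda[x]$ is a discrete valuation ring with uniformiser $\varpi$. We multiply $h$ by a power of $\varpi$ to make it a unit in this ring; this does not change its class in $L^\times/k^\times L^{\times2}$. Then $\Lambda[x]$ is a self-dual $\Lambda$-lattice for $H$.

Put $\Gamma=I\cap\Lambda[x]$. It is contained in $\cO_v[x,y]$, so it is finitely generated over $\cO_v[y]$, and it is stable under $x$. Localisation commutes with intersection, so $\Gamma[1/\varpi]=I$ and $\Lambda\Gamma=\Lambda[x]$. Since $\cO_v[y]=k[y]\cap\Lambda$, the dual of $\Gamma$ under $H$ is $I\cap\Lambda[x]=\Gamma$. Thus $\Gamma$ is reflexive over the two-dimensional regular ring $\cO_v[y]$. It is therefore projective, and $H$ is perfect on it.

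It follows that $\Gamma/y\Gamma$ is a unimodular $\cO_v$-lattice in $L_{1/h}$ which is stable under $x$. As $v\nmid2$, unimodular lattices are classified by rank and determinant. Since $n$ is odd, this one is isometric to $W_{\cO_v}$ after scaling by a unit. Multiplication by $x$ gives the required operator $T$.
\end{proof}

\section{Average of the Prym Selmer Group}\label{sec:average}

Fix $m$ and $d\in K^\times$. For $f\in B^\circ(K_v)$, put $\cL_v(f)=\kappa(P(K_v))\subseteq H^1(K_v,M_f)$. Two of the conditions in Definition \ref{def:admissible} remain to be checked.

\begin{lemma}\label{lem:size}
For every place $v$, we have $\#\cL_v(f)=\|2\|_v^{-g}\,\#M_f(K_v)$.
\end{lemma}

\begin{proof}
The quotient of $H^1(K_v,M_f)$ by $\cL_v(f)$ is $H^1(K_v,Q)[\phi]$. By Tate local duality \cite[I.3.4, I.3.7]{Milne}, this is dual to the cokernel of the dual isogeny on $K_v$-points. Lemma \ref{lem:ambiguous}(3) therefore gives $(\#\cL_v(f))^2=\#H^1(K_v,M_f)$. It also shows that $M_f$, which has order $2^{2g}$, is its own Cartier dual. The local Euler characteristic formula \cite[I.2.8, I.2.13]{Milne} then reads
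\[\#H^1(K_v,M_f)=\|2\|_v^{-2g}\,(\#M_f(K_v))^2.\qedhere\]
\end{proof}

\begin{lemma}\label{lem:constant}
The collection $\cL$ satisfies Definition \ref{def:admissible}(4).
\end{lemma}

\begin{proof}
As $f$ varies, $Q$ and $P$ form abelian schemes over $B^\circ_K$. The map $\phi$ is a torsor under the finite \'etale group scheme $M$ with fibres $M_f$. For $T\in V^\circ$, put
\[\mathcal T_T=\{w\in W:\langle w,T^iw\rangle=0\text{ for }0\leq i\leq n-2,\ \langle w,T^{n-1}w\rangle=1\}/\{\pm1\}.\]
In $L_\alpha$ these equations say that $\alpha w^2=1$. So $\mathcal T$ is an $M$-torsor over $V^\circ$ whose fibre at $T$ has class $\alpha(T)$.

Consider triples consisting of an operator $T$, a point $z$ in the fibre of $P$ over $f_T$, and an isomorphism of torsors $\mathcal T_T\cong\phi^{-1}(z)$. They form a scheme which is finite \'etale over $V^\circ\times_{B^\circ}P$, and hence smooth and proper over $V^\circ$. The set $Y_v$ is the image of its $K_v$-points. It is open by smoothness and closed by properness.

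Let $v\mid\infty$ and $\lambda>0$. The map $(x,y)\mapsto(\lambda x,\lambda^{n/m}y)$ identifies the curves attached to $f_T$ and $f_{\lambda T}$. The induced isomorphism of \'etale algebras changes $\tau$ by a scalar, so it matches $\alpha(T)$ with $\alpha(\lambda T)$. Hence $Y_v$ is stable under scaling.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:selmer}]
The collection $\cL$ is admissible by Propositions \ref{prop:split} and \ref{prop:integral} and Lemmas \ref{lem:size} and \ref{lem:constant}. By Lemma \ref{lem:ambiguous}(2), we have $\Sel_\cL(f)=\Sel_\phi(Q^d_{m,f})$. Now apply Theorem \ref{thm:count}.
\end{proof}

\appendix
\section{A Lemma on Unramified Classes}

The following is a variant of the comparison of Selmer groups under congruences in \cite{GV}. As before, $H^1_\Sigma$ denotes the global classes which vanish on $I_v$ for all $v\notin\Sigma$.

\begin{lemma}\label{lem:devissage}
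Let $A/K$ be an abelian variety, and let $0=F_0\subset\dots\subset F_s=A[2]$ be a Galois-stable filtration. Let $\Sigma$ be a finite set of places containing those dividing $2\infty$. Suppose that, for all $v\notin\Sigma$,
\[\dim_{\QQ_2}(V_2A)^{I_v}\geq\sum_{i=1}^s\dim(F_i/F_{i-1})^{I_v}.\]
Then the image of $A(K_v)$ in $H^1(K_v,A[2])$ is unramified for all $v\notin\Sigma$, and
\[\rk A(K)\leq\sum_{i=1}^s\dim H^1_\Sigma(F_i/F_{i-1}).\]
\end{lemma}

\begin{proof}
Let $v\notin\Sigma$. The group $A[2^\infty]^{I_v}$ has corank $\dim_{\QQ_2}(V_2A)^{I_v}$, so
\[\dim_{\QQ_2}(V_2A)^{I_v}\leq\dim A[2]^{I_v}\leq\sum_{i=1}^s\dim(F_i/F_{i-1})^{I_v}.\]
By hypothesis, both inequalities are equalities.

The first equality says that $A[2^\infty]^{I_v}$ is divisible. The group $A(K_v)$ is the product of a finite $2$-group and a $2$-divisible group. So every point of $A(K_v)$ is divisible by $2$ over the maximal unramified extension of $K_v$. This proves the first claim, and shows that $A(K)/2A(K)$ embeds in $H^1_\Sigma(A[2])$.

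The second equality says that each map $F_i^{I_v}\to(F_i/F_{i-1})^{I_v}$ is surjective. Hence $H^1(I_v,F_{i-1})\to H^1(I_v,F_i)$ is injective, and the sequence
\[H^1_\Sigma(F_{i-1})\to H^1_\Sigma(F_i)\to H^1_\Sigma(F_i/F_{i-1})\]
is exact. The rank bound follows by induction on $i$.
\end{proof}

\end{document}
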